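# Grain Boundary Energies and the Read–Shockley Law in a Microscopic, Elastic Model of Arbitrary Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study systems of identical particles in $\mathbb R^d$, $d\ge2$, whose finite-range interaction favors one crystal structure and responds elastically to small strains. There is no reference configuration, so dislocations, voids and grains of any orientation are admissible. In the regime of surface energy scaling we prove that the Hamiltonian $\Gamma$-converges to a sharp-interface energy for polycrystals. We also prove that a grain boundary with small misorientation $\theta$ has energy comparable to $\theta|\log\theta|$ per unit area, as predicted by Read and Shockley. The proof rests on the one-sided comparison with a spin system that Kitavtsev, Luckhaus and Rüland used for a two-well problem. Here this comparison is carried out on all dyadic scales simultaneously.

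## 1 Introduction

This article deals with the passage from atoms to polycrystals at zero temperature. A configuration whose excess energy is of the order of a surface area is expected to split into rigid grains. The energy of the boundary between two grains is expected to follow a logarithmic law in their misorientation. We prove both statements for elastic particle systems in every dimension.

### 1.1 Macroscopic and semi-discrete models

Read and Shockley [RS] described a boundary with small misorientation $\theta$ as a wall of dislocations with spacing $1/\theta$, and found an energy of order $\theta|\log\theta|$ per unit area. Their computation is based on an ansatz. An ansatz-free lower bound was obtained by Lauteri and Luckhaus [LL] for strain fields with quantized curl. Fortuna, Garroni and Spadaro [FGS] derived the sharp-interface $\Gamma$-limit of such a model. These results are two-dimensional, and their unknown is a globally defined strain field. Phase-field approximations of grain boundary energies that respect the lattice symmetry are studied in [CCGM].

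### 1.2 The microscopic problem

For particle systems, limits at surface scaling were first derived for sticky discs [AFS, DNP]. Friedrich, Kreutz and Schmidt [FKS] obtained a polycrystal energy as the $\Gamma$-limit of that model. Kreutz and Ziereis [KZ] recently extended this to general rigid interactions in arbitrary dimension. In all these limits the lattice cannot be strained, so the mechanism behind the Read–Shockley law is absent. Elastic Hamiltonians without a reference lattice were proposed in [LM]. To our knowledge, two problems have remained open:

- the $\Gamma$-limit for elastic particle systems, even in the plane;
- an ansatz-free Read–Shockley lower bound in three dimensions.

There are two main difficulties. An elastic lattice can rotate gradually, so a change of orientation need not produce a defect at the place where it occurs. Moreover, the local strain is defined only up to the point group, and in general it has no global single-valued representative.

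#### 1.2.1 Setting

**Definition 1.1 (States, frames, orientations).** Let $\mathcal L\subset\mathbb R^d$ be a periodic point set with minimal distance $1$, for instance the triangular, fcc, bcc or hcp crystal. Rigid motions are always orientation preserving. Let $\Gamma$ be the group of rigid motions preserving $\mathcal L$, let $\Lambda$ be the lattice of translations in $\Gamma$, and let $G$ be the finite group of linear parts of $\Gamma$.

A *state* is either the *vacuum* $\emptyset$ or a set $\sigma=g^{-1}(\mathcal L)$ with a rigid motion $g$. We call $g$ a *frame* of $\sigma$. The frames of $\sigma$ form the coset $\Gamma g$, and its *orientation* is $G\nabla g\in G\backslash SO(d)$. We embed this compact manifold smoothly in a Euclidean space, away from the origin, and give the vacuum the orientation $0$. The set of all orientations is denoted by $\mathcal Z$.

For nearby $a,b\in\mathcal Z$, the distance $|a-b|$ is comparable to the misorientation angle.

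For sets $X,Y$, let $\operatorname{dist}_{y,r}(X,Y)$ be the least $\delta\in[0,1]$ such that each point of either set in the open ball $B_r(y)$ lies within distance $\delta$ of the other set. If there is no such $\delta$, it equals $1$. We put
$$\delta_r(y,X):=\min\{\operatorname{dist}_{y,r}(X,\sigma):\ \sigma\text{ a state}\}.$$

**Definition 1.2 (Hamiltonian).** Fix $r_0\in(0,1)$ and $r_1>0$. A *configuration* is a set $X\subset\mathbb R^d$ with mutual distances at least $r_0$. The *site energy* $V(x,X)\ge0$ of $x\in X$ depends only on $(X-x)\cap B_{r_1}$ and satisfies:

- **(H1)** $V(x,X)\le C\,\delta_{r_1}(x,X)^2$.
- **(H2)** For every $r>0$ there are $r'$ and $C_r$ with $\delta_r(y,X)^2\le C_r\sum_{x\in X\cap B_{r'}(y)}V(x,X)$ for all $y\in\mathbb R^d$.

For $A\subset\mathbb R^d$ we set
$$H_\varepsilon(X,A):=\varepsilon^{d-1}\sum_{x\in X,\ \varepsilon x\in A}V(x,X),\qquad H_\varepsilon(X):=H_\varepsilon(X,\mathbb R^d).$$

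Thus small strains cost quadratic energy, and each defect costs a fixed amount. The class contains the planar short-range pair potentials of [AFS] with a narrow, non-degenerate well, as well as many-body potentials for every $\mathcal L$ (see Appendix B).

**Definition 1.3 (Convergence).** Fix a large radius $r_*=r_*(\mathcal L)$. Points $x\in\mathbb Z^d$ are called *sites*, and $q_x:=x+[0,1)^d$. We write $\delta(x):=\delta_{r_*}(x,X)$ and choose a minimizing state $\sigma_x$ by a fixed local rule. Let $z_X$ be the function which equals the orientation of $\sigma_x$ on $q_x$. We write $X_\varepsilon\to u$ if $z_{X_\varepsilon}(\cdot/\varepsilon)\to u$ in $L^1_{\rm loc}$.

#### 1.2.2 Main results

Let $\mathcal P$ be the set of $u\in BV(\mathbb R^d;\mathcal Z)$ whose derivative is concentrated on the jump set $J_u$. Let $\varphi$ be the layer energy from Definition 3.1, and set
$$E_{\rm surf}(u):=\int_{J_u}\varphi(u^-,u^+,\nu_u)\,d\mathcal H^{d-1}\quad\text{for }u\in\mathcal P,\qquad E_{\rm surf}(u):=\infty\quad\text{otherwise}.$$

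**Theorem 1.** *Let $d\ge2$ and assume (H1), (H2). Every sequence of finite configurations with $\sup H_\varepsilon(X_\varepsilon)<\infty$ has a subsequence converging to some $u\in\mathcal P$. Moreover, on finite configurations, $H_\varepsilon$ $\Gamma$-converges to $E_{\rm surf}$ as $\varepsilon\to0$.*

**Theorem 2 (Read–Shockley law).** *Let $\psi(t):=t\log(2+1/t)$. There are $c,C>0$ such that*
$$c\,\psi(|a-b|)\le\varphi(a,b,\nu)\le C\,\psi(|a-b|)\qquad\text{for all }a,b\in\mathcal Z,\ \nu\in S^{d-1}.$$

We do not identify the sharp prefactor of the logarithm. Interactions of infinite range and systems with several ground state structures are not covered.

Let us comment on the proof. For a lattice two-well problem, Kitavtsev, Luckhaus and Rüland [KLR] observed that the Hamiltonian dominates an Ising energy, whose spin records the nearest well (see also [KLLR]). This gives compactness. They then combined the rigid segments of Conti and Schweizer [CS] with a cutting procedure to obtain the $\Gamma$-limit.

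In our problem the spin is the nearest state. It ranges over a continuum, and a comparison on the lattice scale alone says little. We therefore attach a block spin to every dyadic cube that resembles a single state, and show that the Hamiltonian dominates a weighted count of all other cubes (Proposition 2.2). The weight $\ell^{d-2}$ makes a dislocation line contribute equally on each scale, and this produces the logarithm. Table 1 summarizes the analogy.

| | two-well problem [KLR] | this article |
|---|---|---|
| spin | nearest well | nearest state |
| scales | lattice scale | all dyadic scales |
| controlled quantity | number of spin flips | $\sum\ell(Q)^{d-2}$ over disordered cubes |
| limits | laminates | polycrystals |

*Table 1: The two spin comparisons.*

Weighted counts of this kind appear in the wavelet estimates of [CDDD]. We further use rigid segments in higher dimensions as in [JL], the ball construction of Sandier and Jerrard (see [SS]), the averaging device of [HKL], and the blow-up method of [FM]. Standard facts on $BV$ functions are taken from [AFP].

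### 1.3 Organization of the article

Section 2 introduces the block spins and derives compactness and a logarithmic rigidity estimate. Section 3 studies the layer energy and proves Theorems 1 and 2. The spin comparison is proved in Appendix A. Appendix B contains two elementary facts about frames, and the examples.

## 2 Rigidity

### 2.1 Block spins

For a cube $Q$ we denote its side by $\ell(Q)$ and its concentric dilates by $\lambda Q$. Dyadic cubes have side $\ell\in\{1,2,4,\dots\}$, and $Q_\ell(x)$ is the one containing $x$. Two cubes *touch* if their closures intersect. For two states we set
$$d_Q(\sigma,\sigma'):=\min_{g,g'}\ \sup_Q|g-g'|,$$
where $g,g'$ range over their frames. This quantity is $0$ if both states are the vacuum, and $\infty$ if exactly one is. Since frames are affine, $d_{\lambda Q}\le C\lambda\, d_Q$ for $\lambda\ge1$, and the two orientations differ by at most $Cd_Q/\ell(Q)$.

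By Appendix B there is $c_1>0$ with the following properties.

- **(F1)** Distinct frames of the same state differ by at least $c_1$ somewhere on every cube of side at least $1$.
- **(F2)** If $q_x,q_y$ touch and $\delta(x),\delta(y)\le c_1$, then $d_{q_x}(\sigma_x,\sigma_y)\le C(\delta(x)+\delta(y))$.

Let $\eta>0$ be a small parameter. Whenever we write $C\eta$, the constant is independent of $\eta$.

**Definition 2.1 (Block spins).** A dyadic cube $Q$ is *ordered* if there is a state $\sigma_Q$, its *block spin*, such that
$$\delta(x)\le\eta\quad\text{and}\quad d_{q_x}(\sigma_x,\sigma_Q)\le\eta$$
for all sites $x\in3Q$, except for a fraction of at most $10^{-d-1}$. Otherwise $Q$ is *disordered*.

For unit cubes there are no exceptional sites. The following estimate is proved in Appendix A.

**Proposition 2.2 (Comparison with a spin system).** *For every sufficiently small $\eta$ there is $C$ such that, for all configurations and all bounded sets $A$,*
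$$\sum_{Q\text{ disordered},\ 20Q\subset A}\ell(Q)^{d-2}\le C\sum_{x\in A\cap\mathbb Z^d}\delta(x)^2 .$$

By (H2), the right-hand side is controlled by the energy in a slightly larger set. We next show that block spins are consistent across scales.

**Lemma 2.3.** *Let $Q,Q'$ be ordered and touch, with $\ell(Q)\le\ell(Q')\le2\ell(Q)$. Then $d_Q(\sigma_Q,\sigma_{Q'})\le C\eta$ for any choice of their block spins.*

*Proof.* Let $\ell=\ell(Q)$. Since $Q\subset3Q'$, at least $90\%$ of the sites of $Q$ are exceptional for neither cube. Call these sites good. At each of them, $d_{q_x}(\sigma_Q,\sigma_{Q'})\le2\eta$. This settles the case of the vacuum.

Otherwise choose frames $g,g'$ which are $2\eta$-close at one good site. The affine map $f=g-g'$ satisfies $|\nabla f|\le C\eta$. At any other good site, the element of $\Gamma$ realizing the distance has linear part $C\eta$-close to the identity, so it is a translation. Hence $\operatorname{dist}(f(x),\Lambda)\le2\eta$ at all good sites.

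Fix $i$ with $a:=\partial_if\ne0$, and a row of sites in direction $e_i$ of which $90\%$ are good. Let $k=\lceil5\eta/|a|\rceil$, so that $4\eta<k|a|\le C\eta$. For small $\eta$, the sites $x$ and $x+ke_i$ cannot both be good. If $k\le\ell/2$, at least a quarter of the row would fail to be good. Therefore $\ell|a|\le2k|a|\le C\eta$, which gives $|f|\le C\eta$ on $Q$. ∎

Suppose that $Q_1(x),Q_2(x),\dots,Q_m(x)$ are ordered and their block spins are not the vacuum. A *ladder* at $x$ is a choice of frames $g_{x,k}$ of these block spins such that $|g_{x,k}-g_{x,2k}|\le C\eta$ on $Q_k(x)$. By Lemma 2.3 and (F1), each frame at one level extends to exactly one ladder. Summing over the levels gives, for $k\le k'$,
$$|g_{x,k}-g_{x,k'}|\le C\eta\log\frac{2k'}{k}\ \text{ on }Q_k(x),\qquad|\nabla g_{x,k}-\nabla g_{x,k'}|\le\frac{C\eta}{k}.\tag{2.1}$$

Now take ladders at two sites $x,y$, and consider the common levels $k$ at which $Q_k(x)$ and $Q_k(y)$ touch. If $|g_{x,k}-g_{y,k}|<c_1/2$ on $Q_k(x)$ at one such level, then
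$$|g_{x,k}-g_{y,k}|\le C\eta\ \text{ on }Q_k(x)\quad\text{at every such level}.\tag{2.2}$$
Indeed, Lemma 2.3 and (F1) improve the bound $c_1/2$ to $C\eta$, and (2.1) then yields the bound $c_1/2$ at the adjacent levels. We call such ladders *aligned*.

### 2.2 Compactness

We now fix $\eta$ small. In the rest of this section $A$ is open and $\sup H_\varepsilon(X_\varepsilon,A)<\infty$. Passing to a subsequence, the measures $H_\varepsilon(X_\varepsilon,\cdot)$ converge weakly-$*$ in $A$ to a measure $\mu$.

Let $A'\Subset A$. Choose a dyadic number $\ell_*$, comparable to $1/\varepsilon$, such that $20\varepsilon Q$ stays in a fixed compact subset of $A$ for all cubes of side at most $\ell_*$ touching $A'/\varepsilon$. Let $\mathcal D$ consist of the dyadic cubes touching $A'/\varepsilon$ which either are disordered with side at most $\ell_*$, or have side $2\ell_*$. By Proposition 2.2 and (H2),
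$$\sum_{Q\in\mathcal D}\ell(Q)^{d-2}\le C\varepsilon^{1-d}\big(H_\varepsilon(X_\varepsilon,A)+o(1)\big).\tag{2.3}$$

We define the *regularity scale*
$$\rho(x):=\tfrac12\min\{\ell(Q):\ x\in Q\in\mathcal D\}.$$
On $q_x$ we let $\hat z$ be the orientation of the block spin of $Q_{\rho(x)}(x)$. If $\rho(x)=1/2$, we set $\hat z=0$.

Let $q_x,q_y$ have a common face, and let $k=\rho(x)\le\rho(y)$. By Lemma 2.3 and (2.1),
$$|\hat z(x)-\hat z(y)|\le C/k.\tag{2.4}$$
If $k\ge1$ and $Q_k(x)=Q_k(y)$, then $\rho(y)=k$ and there is no jump. Hence a jump occurs only on the boundary of a cube in $\mathcal D$ of side $2k$, or of one of its children. Each $Q\in\mathcal D$ therefore contributes at most $C\ell(Q)^{d-2}$ to the variation of $\hat z$. On a two-dimensional coordinate plane meeting $Q$, it contributes at most $C$ to the variation of the restriction.

**Proposition 2.4.** *Along a subsequence, $X_\varepsilon\to u$ in $A$, with $u\in BV_{\rm loc}(A;\mathcal Z)$ and $|Du|\le C\mu$. Moreover, $\hat z(\cdot/\varepsilon)\to u$ in $L^1(A')$.*

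*Proof.* By (2.3) and (2.4), the variation of $\hat z(\cdot/\varepsilon)$ in $A'$ is at most $CH_\varepsilon(X_\varepsilon,A)+o(1)$. The same holds for every pair of open sets $A'\Subset A''\Subset A$. It thus suffices to show that $(\hat z-z_{X_\varepsilon})(\cdot/\varepsilon)\to0$ in measure.

Fix a dyadic $k$. By (2.3), the sites with $\rho<k$ number $O_k(\varepsilon^{1-d})$. By (F2) and the energy bound, for all but $O_k(\varepsilon^{1-d})$ sites $x$ the state $\sigma_x$ is itself an admissible block spin of $Q_k(x)$. At the remaining sites, Lemma 2.3 and (2.1) give $|\hat z-z_{X_\varepsilon}|\le C/k$. Since $k$ is arbitrary, the claim follows. ∎

### 2.3 Low-angle rigidity

We now improve the bound $|Du|\le C\mu$ by a logarithm wherever the energy density is small. For a function $f$ we write $f_r(y):=r^{-d}\int_{y+[0,r]^d}f$.

**Proposition 2.5.** *Let $u,\mu$ be as above. Let $B=y_0+(0,r)^d$ and assume that $B^*:=y_0+[-100r,100r]^d\subset A$. Then*
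$$\int_B|\nabla u_r|\le\frac{C\,\mu(B^*)}{\log\big(2+r^{d-1}/\mu(B^*)\big)}.$$

*Proof.* By scaling let $r=1$, and to lighten the notation let $y_0=0$. If $\mu(B^*)$ is not small, the claim follows from $|Du|\le C\mu$. So let $m>\mu(B^*)$ be small. We show that the integral is at most $Cm/|\log m|$.

*Step 1: Reduction to the curl.* Let $p=d/(d-1)$. By the Sobolev–Poincaré inequality there is $z_0\in\mathcal Z$ with
$$\|u-z_0\|_{L^p((0,3)^d)}\le Cm.\tag{2.5}$$
We use repeatedly that $\int_B|\nabla f_1|\le C\|f\|_{L^1((0,3)^d)}$. If $z_0=0$, then $|u|\le C|u|^p$, and the claim follows.

Otherwise, after rotating $\mathcal L$, we may assume that $z_0$ is the class of the identity $I$. There is $\kappa=\kappa(\mathcal L)>0$ such that each $z$ with $|z-z_0|\le4\kappa$ has a unique representative $T(z)\in SO(d)$ near $I$, depending smoothly on $z$. We extend $T$ to a Lipschitz map on $\mathcal Z$ and put $R=T(u)$. By Taylor expansion there is a linear map $M$ with
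$$|u-z_0-M(R-I)|+|\operatorname{sym}(R-I)|\le C|u-z_0|^p .$$
The gradient of a matrix field is a linear combination of its curl and of the gradient of its symmetric part. Hence
$$\int_B|\nabla u_1|\le C\int_B|\operatorname{curl}R_1|+Cm^p .$$

Fix $i<j$, and let $L=\lceil1/\varepsilon\rceil$ and $\ell_*\in[L,2L)$. Let $y$ be uniformly distributed in $(0,2L)^d$, and let $S=y+[0,L]e_i+[0,L]e_j$. The $(i,j)$-component of $\operatorname{curl}R_1$ is an average of circulations of $R$ around unit squares. By Proposition 2.4 it therefore suffices to prove
$$\limsup_{\varepsilon\to0}\ \mathbb E\,\Big|\frac1L\int_{\partial S}T(\hat z)\tau\,d\mathcal H^1\Big|\le\frac{Cm}{|\log m|},\tag{2.6}$$
where $\tau$ is the unit tangent.

*Step 2: A good slice.* Let $\Pi$ be the intersection of $(0,3L)^d$ with the plane of $S$. Let $n$ be the number of cubes of $\mathcal D$ touching $\Pi$. By (2.3), $\mathbb E\,n\le CmL$ for small $\varepsilon$. By this and (2.5), except with probability $Cm^{1/2}$, we have $n\le m^{1/2}L$ and $|\hat z-z_0|\le\kappa$ on at least half of $\Pi$.

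On such a slice the variation of $\hat z$ is at most $Cn$. By the coarea formula, for some $\kappa'\in(\kappa,2\kappa)$ the set $\{|\hat z-z_0|>\kappa'\}$ has perimeter at most $Cn$ relative to $\Pi$. It fills at most half of $\Pi$, so its full perimeter is at most $Cn$ as well. Being a union of unit squares, it can be covered by finitely many disjoint closed discs with radii at least $1/2$ and total radius at most $Cn$.

We apply the ball construction [SS, Theorem 4.2]. It provides families $\mathcal B(t)$, $t\ge0$, of disjoint closed discs with increasing unions, which start from the given discs and whose total radius grows by the factor $e^t$. Except at finitely many times, each disc expands concentrically at this exponential rate. In particular, if $s(D)$ denotes the radius of $D$, then for $w\ge0$
$$\int_0^\infty\sum_{D\in\mathcal B(t)}s(D)\int_{\partial D}w\,d\mathcal H^1\,dt\le\int_{\mathbb R^2}w .\tag{2.7}$$

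We stop at $t_*=\frac14|\log m|$, when the total radius is at most $Cm^{1/4}L$. The discs depend only on the slice, and not on the position of $S$ within it. Let $\mathcal A$ be the event that the slice is as above and that $\partial S$ misses all discs of $\mathcal B(t_*)$. Then $\mathbb P(\mathcal A^c)\le Cm^{1/4}$.

*Step 3: Burgers vectors.* Let $U$ be the interior of $\{|\hat z-z_0|\le\kappa'\}\subset\Pi$. At the corresponding sites, all block spins up to level $\rho$ have orientation within $3\kappa$ of $z_0$, by (2.1). We consider only the ladders whose linear parts are given by $T$. At a given site, these differ by translations in $\Lambda$.

Along a closed curve $\gamma\subset U$ we continue such a ladder from cell to cell by alignment. It returns translated by a vector $b(\gamma)\in\Lambda$. The four cells around a vertex touch each other, so $b$ is invariant under homotopies in $U$. Hence, on $\mathcal A$ and for almost every $t\in(0,t_*)$,
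$$b(\partial S)=\sum_{D\in\mathcal B(t),\ D\subset S}b(\partial D).\tag{2.8}$$

To evaluate $b(\gamma)$, fix a dyadic $h\le\ell_*$. In the cell $q_x$ let $\Phi:=g_{x,k(x)}$, where $k(x)=\min\{\rho(x),h\}$. The total increment of $\Phi$ along $\gamma$ is $b(\gamma)$.

Suppose that $\gamma$ crosses the face between $q_x$ and $q_y$, and that $k=k(x)\le k(y)$. By (2.1) and (2.2), $\Phi$ jumps by at most $C\eta\log(2h/k)$, and $\nabla\Phi$ jumps by at most $C\eta/k$. As after (2.4), there is no jump unless one of the following holds:

- $k=h$, and the face lies on the grid of side $h$;
- $k<h$, and the face lies on the boundary of a child of a cube in $\mathcal D$ of side $2k$.

A circle or a square boundary crosses the boundary of a given cube a bounded number of times.

For $\gamma=\partial S$ we take $h=\ell_*$. Then $\nabla\Phi=T(\hat z)$, and
$$\Big|b(\partial S)-\int_{\partial S}T(\hat z)\tau\Big|\le C\log L\cdot\#\{Q\in\mathcal D:\ \overline Q\cap\partial S\ne\emptyset\}.\tag{2.9}$$

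For a circle $\gamma=\partial D$ of radius $s$ we take $h\in(s,2s]$. The modulus of $\int_\gamma\nabla\Phi\,\tau$ is at most $Cs$ times the sum of the jumps of $\nabla\Phi$. Therefore
$$|b(\partial D)|\le C\eta+C\sum_Q\frac{s}{\ell(Q)},$$
where the sum runs over the $Q\in\mathcal D$ with $\ell(Q)\le2s$ and $\overline Q\cap\partial D\ne\emptyset$. If the sum is empty, then $b(\partial D)=0$, because $b(\partial D)\in\Lambda$ and $\eta$ is small. Otherwise the sum absorbs the term $C\eta$. Each cube in the sum satisfies $\mathcal H^1(\partial D\cap3Q)\ge\ell(Q)$. Thus
$$|b(\partial D)|\le Cs\int_{\partial D}w\,d\mathcal H^1,\qquad w:=\sum_{Q\in\mathcal D,\ \overline Q\cap\Pi\ne\emptyset}\ell(Q)^{-2}\chi_{3Q}.\tag{2.10}$$

*Step 4: Conclusion.* The integral of $w$ over the plane is at most $9n$. We integrate (2.8) over $(0,t_*)$ and use (2.10) and (2.7). This gives $t_*|b(\partial S)|\le Cn$ on $\mathcal A$, and so
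$$\mathbb E\big[\chi_{\mathcal A}|b(\partial S)|\big]\le CmL/|\log m| .$$

Next we bound the error in (2.9). A cube of side $\ell$ touches $\partial S$ with probability at most $C(\ell/L)^{d-1}$. By (2.3), $\mathcal D$ contains at most $C\min\{L^{d-1}\ell^{2-d},(L/\ell)^d\}$ cubes of side $\ell$. The expectation of the right-hand side of (2.9) is therefore at most
$$C\log L\sum_{\ell\text{ dyadic}}\min\{\ell,L/\ell\}\le C\sqrt L\,\log L=o(L).$$

On $\mathcal A^c$ we subtract the constant $I$ from $T(\hat z)$ and use Hölder's inequality and (2.5). The contribution of this event to (2.6) is at most $C\,\mathbb P(\mathcal A^c)^{1/d}\,m\le Cm^{1+1/(4d)}$. This proves (2.6). ∎

**Corollary 2.6.** *The measure $Du$ is concentrated on $J_u$.*

*Proof.* Let $\Theta(y)=\limsup_{r\to0}r^{1-d}\mu(B_r(y))$ and $A'\Subset A''\Subset A$. We sum Proposition 2.5 over the cubes of a grid of side $r$ that meet $A'$, and let $r\to0$. Lower semicontinuity and Fatou's lemma give
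$$|Du|(A')\le C\limsup_{r\to0}\int_{A''}\frac{d\mu(y)}{\log\big(2+r^{d-1}/\mu(B_{Cr}(y))\big)}\le C\mu(A''\cap\{\Theta>0\}).$$
The set $\{\Theta>0\}$ is $\sigma$-finite for $\mathcal H^{d-1}$, and the diffuse part of $Du$ does not charge such sets. ∎

## 3 Surface Energies

### 3.1 Setting

**Definition 3.1 (Limiting profiles and layer energy).** Let $u_{a,b,\nu}$ equal $a$ on $\{y\cdot\nu<0\}$ and $b$ on $\{y\cdot\nu>0\}$. We set
$$\varphi(a,b,\nu):=\inf\Big\{\liminf_{j\to\infty}H_{\varepsilon_j}(X_j,Q):\ \varepsilon_j\to0,\ X_j\to u_{a,b,\nu}\text{ in }Q\Big\},$$
where $Q$ also ranges over the open unit cubes centered at $0$ with a face normal to $\nu$.

A diagonal argument, with a slight shrinking of $Q$, shows that $\varphi$ is lower semicontinuous, and hence Borel. For bounded open $A$ we denote the localized upper $\Gamma$-limit by
$$F(u,A):=\inf\Big\{\limsup_{\varepsilon\to0}H_\varepsilon(X_\varepsilon,A):\ X_\varepsilon\to u\text{ in }A\Big\}.$$
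It is increasing in $A$ and $L^1$-lower semicontinuous in $u$.

We call a configuration a *bicrystal* for $(a,b,\nu)$ if it has the form
$$(\sigma^-\cap\{x\cdot\nu<-1\})\cup(\sigma^+\cap\{x\cdot\nu>1\}),$$
with states $\sigma^-,\sigma^+$ of orientations $a,b$. By (H1), its energy per unit area of the interface is bounded.

### 3.2 Properties of the energy and auxiliary results

*Proof of Theorem 2.* Let $\theta=|a-b|$.

*Step 1: The lower bound.* Take a sequence as in Definition 3.1 whose energy converges to $m<\infty$. We apply Proposition 2.5 with $A=Q$ and $B=(-r,0)^d$, where $r=r(d)$ is so small that $B^*\subset Q$. For $u=u_{a,b,\nu}$ the left-hand side is at least $c\theta$. Hence $\theta\le Cm/\log(2+1/m)$. Since $\psi$ is increasing and $\theta$ is bounded, this implies $\psi(\theta)\le Cm$.

*Step 2: The upper bound.* Bicrystals show that $\varphi\le C$, so we may assume that $\theta$ is small. After rotating $\mathcal L$, the orientations $a$ and $b$ are represented by $I$ and by a rotation $R$ with $|R-I|\le C\theta$. Let $v_1,\dots,v_d$ be a basis of $\Lambda$, with dual basis $\xi_1,\dots,\xi_d$. For $\beta\in[0,1]^d$ put
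$$t(x)=\max\{0,\min\{1,\theta\,x\cdot\nu\}\},\qquad w_k(x)=1-t(x)+t(x)\,e^{2\pi i(\xi_k\cdot(R-I)x+\beta_k)} .$$
Then $|\nabla w_k|\le C\theta$. Where $w:=\min_k|w_k|>0$, the map
$$\Phi(x)=x+\sum_k\frac{\arg w_k(x)}{2\pi}\,v_k$$
is well defined modulo $\Lambda$ and satisfies $|\nabla\Phi-I|\le C\theta/w$. It is the identity where $t=0$, and it equals $Rx$ plus a constant where $t=1$.

For a large constant $M$, the set $X=\{x:\ w(x)\ge M\theta,\ \Phi(x)\in\mathcal L\}$ is a configuration. By (H1), $V(x,X)\le C\min\{1,\theta^2/w(x)^2\}$, and $V$ vanishes outside the slab $-C\le x\cdot\nu\le1/\theta+C$. Since $|1-t+te^{2\pi i\beta}|\ge c(|t-\frac12|+|\beta-\frac12|)$ on $[0,1]^2$, we have
$$\int_0^1\!\!\int_0^1\min\Big\{1,\frac{\theta^2}{|1-t+te^{2\pi i\beta}|^2}\Big\}\,d\beta\,dt\le C\theta^2|\log\theta| .$$
Thus, for each small $\varepsilon$, some choice of $\beta$ gives $H_\varepsilon(X,Q)\le C\theta|\log\theta|$. These configurations converge to $u_{a,b,\nu}$. ∎

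The next result plays the role of the cutting procedure in [CS, KLR].

**Proposition 3.2 (Cutting).** *Let $A'\Subset A$ and $B$ be bounded open sets. Let $X_\varepsilon\to u$ in $A$ and $Y_\varepsilon\to u$ in $B$, with bounded energies on these sets. Then there are configurations $Z_\varepsilon\to u$ in $A'\cup B$ which agree with $Y_\varepsilon$ outside $A/\varepsilon$ and satisfy*
$$H_\varepsilon(Z_\varepsilon,A'\cup B)\le H_\varepsilon(X_\varepsilon,A)+H_\varepsilon(Y_\varepsilon,B)+o(1).$$

*Proof. Step 1: Good cubes.* Fix a large $\ell$ and a grid of cubes $P$ of side $\ell^2$. Call $P$ *good* if $3P\subset(A\cap B)/\varepsilon$ and if there are a state $\sigma$ and a vector $|a|\le C$ such that, on $3P$, the sets $X_\varepsilon$ and $Y_\varepsilon$ are $1/\ell$-close to $\sigma$ and $\sigma+a$, respectively.

By (H2), for any fixed accuracy both configurations are close to states on all but $O(\varepsilon^{1-d})$ of the cubes. The difference of their orientations tends to zero in measure. Hence the cubes which are not good and meet $(A\cap B)/\varepsilon$ have total volume $o(\varepsilon^{-d})$.

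*Step 2: Interpolation.* Let $f=\operatorname{dist}(\cdot,A'/\varepsilon)$ and
$$\Sigma=\{t<f<t+3\ell\},\qquad\chi=\max\{0,\min\{1,(f-t-\ell)/\ell\}\}.$$
In a good cube the atoms of $X_\varepsilon$ and $Y_\varepsilon$ have the form $p+\xi(p)$ and $p+a+\zeta(p)$, with $p\in\sigma$ and $|\xi|,|\zeta|\le1/\ell$. Let $Z_P$ consist of the points
$$p+(1-\chi(p))\,\xi(p)+\chi(p)\,(a+\zeta(p)).$$
We define $Z_\varepsilon$ as the union of:

- the atoms of $X_\varepsilon$ in $\{f\le t\}$;
- the atoms of $Y_\varepsilon$ in $\{f\ge t+3\ell\}$;
- for each good $P$, the points of $Z_P$ in $\Sigma\cap P$ at distance at least $1$ from $\partial P$.

Near the two sides of $\Sigma$, the set $Z_P$ agrees with $X_\varepsilon$ and $Y_\varepsilon$, respectively. So $Z_\varepsilon$ is a configuration for large $\ell$.

*Step 3: Energy estimate.* Only atoms within distance $r_1$ of $\Sigma$ change their energy. If such an atom lies in a good cube, farther than $r_1+2$ from its boundary, then $\delta_{r_1}\le C/\ell$ and $V\le C/\ell^2$. The other atoms have $V\le C$. They lie in cubes which are not good, or in a set of volume fraction $C/\ell^2$.

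There are at least $c/(\varepsilon\ell)$ disjoint choices of $\Sigma$ inside $A/\varepsilon$, with $c=c(A',A)$. Summed over these choices, the energy of the affected atoms is at most $C\varepsilon^{-d}(\ell^{-2}+o(1))$. For the best choice, their contribution to $H_\varepsilon$ is at most $C/\ell+o(1)$. Since $\varepsilon\Sigma$ has vanishing volume, $Z_\varepsilon\to u$. A diagonal choice $\ell\to\infty$ concludes the proof. ∎

By induction, Proposition 3.2 implies
$$F(u,A)\le\sum_iF(u,A_i)\quad\text{for every finite open cover }\{A_i\}\text{ of }\overline A.\tag{3.1}$$
It also allows us to pass from a subsequence to the full sequence.

**Lemma 3.3.** *$F(u_{a,b,\nu},A)\le\varphi(a,b,\nu)\,\mathcal H^{d-1}(\overline A\cap\nu^\perp)$. The same holds for translated profiles.*

*Proof.* Let $Q,\varepsilon_j,X_j$ realize $\varphi$ up to an error $s>0$, and let $Y_j$ be any sequence of bicrystals. We apply Proposition 3.2 with the sets $(1-2s)Q\Subset(1-s)Q$ and $Q\setminus(1-3s)\overline Q$. It modifies $Y_j$ within $(1-s)Q/\varepsilon_j$ so that the energy in $Q$ is at most $\varphi+Cs+o(1)$.

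The sequence $Y_j$ was arbitrary. Hence there is one large $j$ for which *every* bicrystal admits such a modification, with energy at most $\varphi+Cs$. Translates of a bicrystal along $\nu^\perp$ are bicrystals. We may therefore fix one bicrystal, tile $\nu^\perp$ by translates of $Q/\varepsilon_j$, and modify it in each tile. As $\varepsilon\to0$ with $j$ fixed, this configuration converges to $u_{a,b,\nu}$, with energy at most $\varphi+Cs$ per unit area. ∎

### 3.3 Proof of the $\Gamma$-convergence result

*Proof of compactness.* By Proposition 2.4 and Corollary 2.6, a subsequence converges to some $u$ whose derivative is finite and concentrated on $J_u$. The set of sites with $\sigma_x\ne\emptyset$ is finite. By (F2), each of its boundary edges has an endpoint with $\delta>c_1$. The isoperimetric inequality bounds its cardinality by $C\varepsilon^{-d}$. Hence $u\in L^1$, and $u\in\mathcal P$. ∎

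*Proof of the $\Gamma$-$\liminf$ inequality.* We may assume that the energies are bounded and converge. Then $u\in\mathcal P$, and the energy measures converge along a subsequence to some $\mu$.

For $\mathcal H^{d-1}$-almost every $y\in J_u$, the blow-up of $u$ at $y$ is $u_{u^-,u^+,\nu_u}$. Moreover, the density of $\mu$ with respect to $\mathcal H^{d-1}\llcorner J_u$ equals $\lim_{r\to0}r^{1-d}\mu(y+rQ)$, where $Q$ is a cube as in Definition 3.1. Choose $r_j\to0$ with $\mu(\partial(y+r_jQ))=0$, and then $\varepsilon_j\ll r_j$. Translate $X_{\varepsilon_j}$ by the site nearest to $y/\varepsilon_j$. With the parameter $\varepsilon_j/r_j$, this is an admissible sequence in Definition 3.1, and its energy tends to the density. So the density is at least $\varphi(u^-,u^+,\nu_u)$, and $\mu(\mathbb R^d)\ge E_{\rm surf}(u)$. ∎

*Proof of the $\Gamma$-$\limsup$ inequality.* We write
$$\Psi(u,A)=\int_{J_u\cap A}\psi(|u^+-u^-|)\,d\mathcal H^{d-1}.$$

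*Step 1: A rough bound.* We claim that
$$F(u,A)\le C\,\Psi(u,A'')\qquad\text{for }u\in\mathcal P,\ A\Subset A''.\tag{3.2}$$

Suppose first that $u$ is constant on the cubes of a grid. We cover $\overline A$ by the open cubes, by neighborhoods of the open faces, and by the $s$-neighborhood of the $(d-2)$-skeleton. On the cubes, $F=0$. On the faces we use Lemma 3.3 and Theorem 2. Near the skeleton we juxtapose states with gaps between them, at a cost which vanishes as $s\to0$. Now (3.1) gives (3.2).

For general $u$, let $u^r$ equal $u(y+rk)$ on $y+r(k+[0,1)^d)$ for $k\in\mathbb Z^d$, where $y$ is uniformly distributed in $[0,r)^d$. On almost every line, $u$ is a pure jump function. Since $\psi$ is increasing and subadditive, $\psi(|u(x+re_i)-u(x)|)$ is at most the sum of $\psi$ over the jumps on the segment $[x,x+re_i]$. For $A\Subset A_1\Subset A''$ and small $r$, slicing therefore gives
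$$\mathbb E\,\Psi(u^r,A_1)\le C\,\Psi(u,A'').$$
Also $\mathbb E\|u^r-u\|_{L^1}\to0$. Lower semicontinuity of $F$ yields (3.2).

*Step 2: The sharp bound.* Let $u\in\mathcal P$ have compact support in $A$, and assume that $\lambda:=\varphi\,\mathcal H^{d-1}\llcorner J_u$ is finite. For $y\in J_u$ let $u_y$ be the flat profile through $y$ with the data of $u$ at $y$, and let $\varphi(y)>0$ be its layer energy. Let $\omega$ be the volume of the unit ball in $\mathbb R^{d-1}$, and fix $s>0$.

By differentiation of measures and Fubini's theorem, $\lambda$-almost every $y$ has arbitrarily small radii $r$ with $\lambda(\partial B_r(y))=0$ and
$$\omega r^{d-1}\varphi(y)\le(1+s)\,\lambda(B_r(y)),\qquad\int_{\partial B_r(y)}\psi(|u-u_y|)\,d\mathcal H^{d-1}\le s\,r^{d-1}\varphi(y).$$
By the Vitali–Besicovitch theorem, finitely many such balls $B_i$ with disjoint closures cover all but $s$ of the mass of $\lambda$. They can be taken inside an open set of Lebesgue measure less than $s$.

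Let $v=u_{y_i}$ in $B_i$ and $v=u$ elsewhere. We cover $\overline A$ by the $B_i$ and by a small neighborhood of $\overline A\setminus\bigcup_iB_i$. Using (3.1), Lemma 3.3, (3.2) and $\psi\le C\varphi$, we obtain
$$F(v,A)\le\sum_i\omega r_i^{d-1}\varphi(y_i)+C\,\Psi\Big(v,\mathbb R^d\setminus\bigcup_iB_i\Big)+s\le(1+Cs)\,E_{\rm surf}(u)+Cs .$$
As $s\to0$ we have $v\to u$ in $L^1$. Hence $F(u,A)\le E_{\rm surf}(u)$.

*Step 3: Conclusion.* By Proposition 3.2 we can glue a recovery sequence in $A$ to the empty configuration outside the support of $u$. This gives finite configurations $X_\varepsilon\to u$ with $\limsup H_\varepsilon(X_\varepsilon)\le E_{\rm surf}(u)$.

For general $u\in\mathcal P$, the set $\{u\ne0\}$ has finite volume. So there are radii $r_j\to\infty$ with $\mathcal H^{d-1}(\partial B_{r_j}\cap\{u\ne0\})\to0$, and then $\limsup_j E_{\rm surf}(u\chi_{B_{r_j}})\le E_{\rm surf}(u)$. A diagonal argument completes the proof of Theorem 1. ∎

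## Appendix A. Mapping the Particle System to a Spin System

In this appendix we prove Proposition 2.2. We show that a cube can be disordered for only two reasons. Either it contains many much smaller disordered cubes, or it contains energy away from them.

Let $K\ge4$ be dyadic, and let $Q$ be a dyadic cube of side $\ell\ge K$. We set
$$\mathcal F(Q):=\{P\text{ disordered}:\ \ell(P)\le\ell/K,\ 9P\cap9Q\ne\emptyset\},\qquad N(Q):=\bigcup_{P\in\mathcal F(Q)}9P .$$

**Lemma A.1.** *There is $c_0=c_0(d,\mathcal L)>0$ with the following property. For every $K$ and every $\eta\le\eta_0(K)$ there is $\tau>0$ such that $Q$ is ordered whenever*
$$\sum_{P\in\mathcal F(Q)}\ell(P)^{d-1}\le c_0\,\ell^{d-1}\quad\text{and}\quad\sum_{x\in9Q\setminus N(Q)}\delta(x)^2\le\tau\,\ell^{d-2}.\tag{A.1}$$

*Proof.* Constants $C$ do not depend on $c_0,K,\eta,\tau$. Constants $C_K$ may depend on $K$. We use two consequences of Fubini's theorem for a uniformly distributed pair $(y,y')$ in a cube of side comparable to $\ell$. The segment $[y,y']$ meets a given set of diameter $s$ with probability at most $C(s/\ell)^{d-1}$. For $f\ge0$,
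$$\mathbb E\int_{[y,y']}f\,d\mathcal H^1\le C\ell^{1-d}\int f.\tag{A.2}$$

*Step 1: The majority phase.* Let $N^+$ be the union of the closed cubes $11P$ with $P\in\mathcal F(Q)$. By (A.1), all but a fraction $Cc_0$ of the segments in $3Q$ miss $N^+$. Fix $y_*\in3Q\setminus N^+$ such that $[y_*,y]$ misses $N^+$ for all but a fraction $Cc_0$ of the points $y\in3Q$.

Let $k_0=\ell/K$. Let $\mathcal C$ be the family of ordered cubes of side $k_0$ in $9Q$ that are connected to the one containing $y_*$ by a chain of such cubes, each touching the next. Let $\Omega$ be the set of sites in these cubes which lie outside $N(Q)$. For every site $x\in9Q\setminus N(Q)$, all the cubes $Q_1(x),\dots,Q_{k_0}(x)$ are ordered.

Let $W$ be the set of points in $5Q\setminus N^+$ whose unit cell has all its corners in $\Omega$. Then $y_*\in W$, and a curve in $5Q\setminus N^+$ which starts in $W$ stays in $W$. Hence
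$$|3Q\setminus W|\le Cc_0\,\ell^d.\tag{A.3}$$
If one block spin in $\mathcal C$ is the vacuum, then by Lemma 2.3 $\sigma_x=\emptyset$ and $\delta(x)\le\eta$ for all $x\in\Omega$. In that case $Q$ is ordered by (A.3). We assume from now on that this does not occur.

*Step 2: A single-valued chart.* Chains in $\mathcal C$ have length at most $(9K)^d$. By Lemma 2.3, the block spins in $\mathcal C$ have frames which are $C_K\eta$-close on $9Q$ to a single rigid motion. After moving $\mathcal L$, we may take this motion to be the identity.

For $x\in\Omega$ we take the ladder whose top is the chosen frame. We let $g_x$ be the frame of $\sigma_x$ which is $\eta$-close to $g_{x,1}$ on $q_x$. If $\eta\le\eta_0(K)$, all these ladders are aligned. We set $\Phi(x):=g_x(x)$ and claim that
$$|(\Phi(x)-x)-(\Phi(x')-x')|\le C_K\eta\,|x-x'|\qquad\text{for }x,x'\in\Omega.\tag{A.4}$$

Let $k$ be the smallest dyadic number with $k\ge|x-x'|$. If $k\le k_0$, then $Q_k(x)$ and $Q_k(x')$ touch. By (2.1) and (2.2), the values $\Phi(x)$ and $\Phi(x')$ lie within $C\eta\log(2k)$ of $g_{x,k}(x)$ and $g_{x,k}(x')$, and $|\nabla g_{x,k}-I|\le C_K\eta$. This gives (A.4). If $k>k_0$, we use $|\Phi-\mathrm{id}|\le C_K\eta+C\eta\log(2k_0)$ on $\Omega$.

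We extend $\Phi-\mathrm{id}$ to $\mathbb Z^d$ with Lipschitz constant $C_K\eta$, and interpolate multilinearly on the unit cells. For small $\eta$, the map $\Phi$ is a $2$-bi-Lipschitz homeomorphism of $\mathbb R^d$. Moreover, for $y,y'\in3Q$ the curve $\Phi^{-1}([\Phi(y),\Phi(y')])$ stays in $5Q$.

Let $q_x$ meet $W$, and let $\delta^+(x)$ be the sum of $\delta$ over its corners. The frames at these corners are $C\eta$-close. By (F1) and (F2), they are then $C\delta^+(x)$-close. Therefore
$$|\Phi-g_x|+|\nabla\Phi-\nabla g_x|\le C\delta^+(x)\quad\text{on }q_x.\tag{A.5}$$
For $e:=\chi_W\operatorname{dist}(\nabla\Phi,SO(d))$, the Cauchy–Schwarz inequality and (A.1) now give
$$\ell^{1-d}\int e\le C\sqrt\tau.\tag{A.6}$$

*Step 3: Rigid segments.* As in [CS], we use straight segments both before and after applying $\Phi$. For almost every pair $y,y'\in3Q\cap W$ the following holds. If $[y,y']$ misses $N^+$, it lies in $W$, and
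$$|\Phi(y)-\Phi(y')|\le|y-y'|+\int_{[y,y']}e\,d\mathcal H^1 .$$
If $[\Phi(y),\Phi(y')]$ misses $\Phi(N^+)$, its preimage lies in $W$, and
$$|y-y'|\le|\Phi(y)-\Phi(y')|+C\int_{[\Phi(y),\Phi(y')]}e\circ\Phi^{-1}\,d\mathcal H^1 .$$
Since $\Phi$ is $2$-bi-Lipschitz, the two Fubini estimates apply to the image segments as well. Put $\xi:=\sqrt\tau/c_0$. By (A.1)–(A.3), (A.6) and Markov's inequality, all but a fraction $Cc_0$ of the pairs in $3Q$ are *rigid*, in the sense that
$$\big||\Phi(y)-\Phi(y')|-|y-y'|\big|\le C\xi .$$

*Step 4: Conclusion.* Choose points $y_0,\dots,y_d$ at random in balls of radius $c\ell$ around the vertices of a regular simplex of side $\ell$ in $3Q$. If $c_0$ is small, there is a choice for which these points are pairwise rigid, and for which all but a fraction $Cc_0$ of the points $y\in3Q$ form a rigid pair with each $y_i$.

There is then an isometry $g$ with $|\Phi(y_i)-g(y_i)|\le C\xi$ for all $i$. It preserves orientation, because $\Phi-\mathrm{id}$ has a small Lipschitz constant. For $y$ as above,
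$$\big||\Phi(y)-g(y_i)|^2-|g(y)-g(y_i)|^2\big|\le C\xi\ell .$$
Subtracting the relation for $i=0$ from the others gives
$$|(\Phi(y)-g(y))\cdot(g(y_i)-g(y_0))|\le C\xi\ell\qquad\text{for all }i.$$
Hence $|\Phi(y)-g(y)|\le C\xi$.

Consequently, all but a fraction $Cc_0$ of the sites $x\in3Q$ have the following three properties: the cell $q_x$ meets $W$, we have $\delta^+(x)\le\xi$, and $|\Phi-g|\le C\xi$ on half of $q_x$. By (A.5), the affine maps $g_x$ and $g$ then differ by at most $C\xi$ on all of $q_x$.

We fix $c_0$ so that $Cc_0\le10^{-d-1}$, and finally $\tau$ so that $C\xi\le\eta$. Then $Q$ is ordered, and $g$ is a frame of its block spin. ∎

*Proof of Proposition 2.2.* Let $\mathcal G$ be the finite family of disordered cubes with $20Q\subset A$, and let $\mathcal N=\sum_{Q\in\mathcal G}\ell(Q)^{d-2}$. If $Q\in\mathcal G$ and $P\in\mathcal F(Q)$, then $20P\subset20Q$, so $P\in\mathcal G$.

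After decreasing $\tau$, (F2) shows that a cube of side less than $K$ is ordered if $\sum_{x\in9Q}\delta(x)^2\le\tau$. So the cubes of side less than $K$ contribute at most $C_K\tau^{-1}\sum_{x\in A}\delta(x)^2$ to $\mathcal N$.

For every other $Q\in\mathcal G$, Lemma A.1 gives
$$\ell(Q)^{d-2}\le\frac1{c_0}\sum_{P\in\mathcal F(Q)}\frac{\ell(P)}{\ell(Q)}\,\ell(P)^{d-2}+\frac1\tau\sum_{x\in9Q\setminus N(Q)}\delta(x)^2 .$$
We sum this over $Q$. A given $P$ belongs to $\mathcal F(Q)$ for at most $C$ cubes $Q$ of each side length, and only if $\ell(Q)\ge K\ell(P)$. Hence the first terms add up to at most $C\mathcal N/(c_0K)$. We fix $K$ so that this is at most $\mathcal N/2$.

For the second terms, suppose that $x\in9Q\cap9Q'$ with $Q,Q'\in\mathcal G$ and $\ell(Q')\le\ell(Q)/K$. Then $x\in N(Q)$. Thus each site is counted on at most $\log_2K$ scales, and at most $C$ times on each. Altogether,
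$$\mathcal N\le\frac{\mathcal N}2+\frac{C_K}{\tau}\sum_{x\in A}\delta(x)^2 ,$$
which proves the claim. ∎

## Appendix B. Frames and Examples

*Proof of (F1) and (F2).* An element of $\Gamma$ other than the identity is either a translation of length at least $1$, or has a linear part in the finite set $G\setminus\{I\}$. This gives (F1).

In the situation of (F2), the states $\sigma_x$ and $\sigma_y$ are $\delta$-close on $B_{r_*/2}(x)$, where $\delta=\delta(x)+\delta(y)$. For large $r_*$, either both are the vacuum or neither is. In the second case we normalize so that one state is $\mathcal L$, the center of the ball lies in a fixed fundamental cell, and the other state has a frame $g$ in a fixed compact set.

Fix $d+1$ affinely independent points of $\mathcal L$ near that cell. Only finitely many $g$ in the compact set map these points into $\mathcal L$. So for large $r_*$, exact agreement of the two states on the ball forces $g\in\Gamma$. By compactness, if $\delta$ is small then $g$ is close to $\Gamma$, and we may assume that it is close to the identity. Then $g$ moves each of the $d+1$ points by at most $\delta$. Hence $|g-\mathrm{id}|\le C\delta$ on the cell. ∎

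**Many-body potentials.** For any $\mathcal L$ and any $r\ge3r_*$, every finite-range site energy $V(x,X)$ which is comparable to $\delta_r(x,X)^2$ satisfies (H1) and (H2). For (H2) we may assume that the ball contains an atom and that the energy on the right-hand side is small. Then (F2) propagates one state from this atom over the whole ball.

**Pair potentials.** Let $d=2$, $\alpha\le1/100$ and $r_0=1-\alpha$, and let $\mathcal L$ be the triangular lattice. Assume that $v=0$ on $(1+\alpha,\infty)$ and
$$c(s-1)^2\le v(s)+1\le C(s-1)^2\quad\text{for }|s-1|\le\alpha .$$
Put $V(x,X)=3+\frac12\sum_{y\ne x}v(|x-y|)$, so that the total energy is the pair energy plus $3\#X$.

Each atom has at most six neighbors within distance $1+\alpha$. Hence $V\ge0$, and (H1) holds. Suppose that the energy in a large ball equals $s^2$, with $s$ small. Then each atom there has six neighbors at distance $1+O(s)$, and no two atoms are closer than $1-O(s)$. The neighbors therefore form a regular hexagon up to an error $O(s)$. Chaining these hexagons gives (H2).
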